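\documentclass[11pt,reqno]{amsart}

\usepackage[margin=32mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\vac}{|0\rangle}
\newcommand{\ox}{\otimes}
\newcommand{\del}{\partial}
\newcommand{\bos}{\mathrm{bos}}
\newcommand{\pf}{\mathrm{par}}
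\newcommand{\diag}{\mathrm{diag}}

\numberwithin{equation}{section}

\begin{document}

\title[Integrals of motion of the Ising model in a magnetic field]{Integrals of motion of the Ising model\\ in a magnetic field from affine Gaudin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local integrals of motion of the critical Ising model in a magnetic field. We prove that there is one of every spin coprime to $30$, as Zamolodchikov conjectured, that there are no others, and that they commute. We prove the corresponding statement for the adjoint perturbation of every unitary coset minimal model of a simply-laced $W$-algebra, other than the free fermion. The main tool is an equation of hypergeometric type for the conserved charges of affine Gaudin models.
\end{abstract}

\maketitle

\section{Introduction}

The chiral algebra of the \emph{critical Ising model} is the simple Virasoro vertex algebra $L(\frac12,0)$. One turns on a magnetic field by perturbing the model with the spin field $\sigma$, the highest weight vector of the irreducible module $L(\frac12,\frac1{16})$. A \emph{local integral of motion of spin $s$} of the perturbed model is a state $X\in L(\frac12,0)$ of conformal weight $s+1$, taken modulo the image of $L_{-1}$, such that
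\begin{equation}\label{ising}
X_{(0)}\sigma \in L_{-1}\,L(\tfrac12,\tfrac1{16}).
\end{equation}
This says that the current $X$ stays conserved to first order in the field. Higher orders are excluded on dimensional grounds. By comparing characters, Zamolodchikov \cite{Z1,Z2} showed that \eqref{ising} has solutions for $s=1,7,11,13,17,19$. He conjectured that the list continues through all integers coprime to $30$, in keeping with the scattering theory of eight particles which he proposed; see \cite{Del} for a review. These integers are the \emph{exponents} of $\mathsf E_8$, repeated modulo the Coxeter number.

The accepted explanation goes through the coset construction \cite{GKO}. For a simply-laced Lie algebra $\g$, the coset of $\widehat\g_k\oplus\widehat\g_1$ by the diagonal $\widehat\g_{k+1}$ is a $W$-algebra \cite{ACL}, and its perturbation by the adjoint field is described by affine Toda theory \cite{EY,HM,FZ}. The Ising model in a magnetic field is the case $\g=\mathsf E_8$, $k=1$. For \emph{generic} $k$, Feigin and Frenkel \cite{FF92,FF96} proved that the spins of the integrals of motion are the exponents. This does not decide the conjecture, because at integer $k$ one divides by a large ideal of null vectors. An integral of motion may fall into the ideal, and a state may be conserved only modulo null vectors. Both things happen. Infinitely many quantum KdV charges vanish in the minimal models $(2,2n+1)$ \cite{DM,MNRT}. In the Ising model itself, the spin $5$ charge of the generic $\phi_{1,2}$ perturbation vanishes, while the thermal perturbation acquires extra charges \cite[\S4]{ARW}. To our knowledge it had not been proved that all the spins coprime to $30$ occur, nor that no others do.

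Here we prove both statements, together with their analogues for every simply-laced $\g$ and every integer $k\geq1$, apart from the thermal Ising model $(\g,k)=(\slt,1)$. Our results concern the algebraic condition \eqref{ising}; we do not construct the massive field theories.

We start from an idea of Lacroix, Vicedo and Young \cite{LVY1,LVY2}, which builds on \cite{FFsol}. They propose that the local Hamiltonians of the affine Gaudin model with levels $k_i$ at points $z_i$ are hypergeometric integrals
\begin{equation}\label{hyp}
\int_\gamma \prod_i (x-z_i)^{-sk_i/h}\,\varsigma_s(x)\,dx ,
\end{equation}
where $h$ is the Coxeter number, $\gamma$ is a Pochhammer contour, and the densities $\varsigma_s(x)$ commute only up to translates and twisted derivatives. In \cite{LVY2} they carry this out in type $\mathsf A$ for $s=1,2$, and find that for two points the integrals are the first two integrals of motion of the coset. Now for \emph{three} points, integrals like \eqref{hyp} form a local system in the cross-ratio. When $z_i$ meets $z_j$ the pinched contour has exponent $-s(k_i+k_j+h)/h$, and its leading coefficient is a Hamiltonian of the coset at those two points. The exponents of a hypergeometric equation are not independent. So a charge seen in a collision at generic level should force a non-zero charge to appear in a collision at integer level. We turn this expectation into a proof. The densities $\varsigma_s(x)$ are never needed, because the differential equation can be built from the quadratic Hamiltonians alone.

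\bigskip

The plan is the following.

In \S\ref{sec: cosets} we collect some facts about local charges and cosets, and state the main result, Theorem \ref{thm: main}. We also recall what we need from \cite{FF96,ACL} at generic level.

In \S\ref{sec: pencils} we embed the coset in two Gaudin models, one with a third marked point and one with a constant term in its Lax matrix. In each we find a twisted derivative $\nabla$ which preserves the quadratic Hamiltonian up to a multiple of itself and the translation operator. We use it to show that every integral of motion of the coset extends to a conserved charge of the Gaudin model, Theorem \ref{thm: extend}. This step is an algebraic form of the dimensional argument in \cite{Z1}.

In \S\ref{sec: three} we study the Fuchsian equation defined by $\nabla$ for three points, and deduce that no exponent is lost at integer level.

In \S\ref{sec: two} we take the constant term to be an eigenvector of a Coxeter element. We show that an integral of motion of spin $s$ is determined by a vector in the $e^{2\pi i s/h}$-eigenspace of that element. This gives the upper bound and commutativity.

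Lastly, \S\ref{sec: ising} spells out the result for the Ising model and some of its relatives.

\section{Local charges and coset models}\label{sec: cosets}

\subsection{Local charges}
The ground field is $\CC$, and our reference for vertex algebras is \cite{FBZ}. Each vertex algebra $V$ below has a conformal vector $\omega$, with modes $L_n\coloneqq\omega_{(n+1)}$ and translation operator $T=L_{-1}$. It is graded by weight, $V=\bigoplus_{n\geq0}V_n$, with $V_0=\CC\vac$ and $\dim V_n<\infty$. We shall constantly use the identities
\begin{gather}
[A_{(m)},B_{(n)}]=\sum_{j\geq0}\binom mj (A_{(j)}B)_{(m+n-j)},\qquad (TA)_{(n)}=-nA_{(n-1)},\label{com}\\
A_{(n)}B=\sum_{j\geq0}(-1)^{n+j+1}\frac{T^j}{j!}B_{(n+j)}A.\label{skew}
\end{gather}
A \emph{local charge of spin $s$} is an operator $X_{(0)}\in\End V$ with $X\in V_{s+1}$. Local charges are derivations of $V$ and commute with $T$. Those of negative spin are zero. The commutator of local charges of spins $s$ and $s'$ is a local charge of spin $s+s'$. By \eqref{com},
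\begin{equation}\label{boost}
u_{(0)}X=TY\quad\Longrightarrow\quad [u_{(1)},X_{(0)}]=(u_{(1)}X-Y)_{(0)}.
\end{equation}

\begin{lemma}\label{lem: T}
\leavevmode
\begin{itemize}
\item[$(i)$] Let $v$ be a vector in a Virasoro module, with $L_nv=0$ for large $n$. If $L_{-1}v=0$ then $L_0v=0$.
\item[$(ii)$] Let $X\in V_{s+1}$ with $s\geq1$. Then $X_{(0)}=0$ if and only if $X\in TV_s$.
\end{itemize}
\end{lemma}
\begin{proof}
If $L_{n+1}v=0$ with $n\geq0$, then $(n+2)L_nv=[L_{n+1},L_{-1}]v=0$. Descending induction gives $(i)$. By \eqref{skew} we have $X_{(0)}\omega=T(sX+TZ)$ for some $Z\in V_s$. If this vanishes then $sX+TZ=0$ by $(i)$. The converse is part of \eqref{com}.
\end{proof}

\subsection{Splittings}
By a \emph{splitting} of $V$ we mean a pair of decompositions
\begin{equation*}
\omega=\omega'+\omega'',\qquad V=\bigoplus_\lambda M^\lambda\ox N^\lambda,
\end{equation*}
such that the modes $L'_n$ of $\omega'\in V_2$ and $L''_n$ of $\omega''\in V_2$ come from Virasoro actions on the $M^\lambda$ and the $N^\lambda$ respectively, with $L'_0$ and $L''_0$ diagonalizable. Put $T'\coloneqq L'_{-1}$ and $T''\coloneqq L''_{-1}$. These are derivations, so $V'\coloneqq\ker T''$ and $V''\coloneqq\ker T'$ are vertex subalgebras.

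\begin{lemma}\label{lem: split}
\leavevmode
\begin{itemize}
\item[$(i)$] The subalgebras $V'$ and $V''$ commute. If $X\in V'$ has weight $s+1$ then $[L'_0,X_{(0)}]=sX_{(0)}$ and $[L''_0,X_{(0)}]=0$. The same holds with $'$ and $''$ exchanged.
\item[$(ii)$] A local charge of spin $s\geq0$ which commutes with $T'$ is equal to $X'_{(0)}+X''_{(0)}$ for some $X'\in V'$ and $X''\in V''$ of weight $s+1$.
\end{itemize}
\end{lemma}
\begin{proof}
For $A\in V'$ and $B\in V''$ we have $T'(A_{(n)}B)=(TA)_{(n)}B=-nA_{(n-1)}B$. Since $A_{(n)}B$ vanishes for large $n$, it vanishes for all $n\geq0$. If $X\in V'$ then $L''_0X=0$ by Lemma \ref{lem: T}, so $[L''_0,X_{(0)}]=0$ by \eqref{boost}. As $L_0'=L_0-L_0''$, this proves $(i)$.

Suppose $X_{(0)}$ commutes with $T'$. By Lemma \ref{lem: T}, $T'X=TY$ for some $Y\in V_{s+1}$, that is, $T'(X-Y)=T''Y$. The tensor product decomposition gives $T'V\cap T''V=T'T''V$, so both sides equal $T'T''Z$ for some $Z\in V_s$. Then $X'\coloneqq Y-T'Z$ lies in $V'$, and $X''\coloneqq X-Y-T''Z$ lies in $V''$, and $X=X'+X''+TZ$.
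\end{proof}

\subsection{Cosets}
Let $\g$ be a simple Lie algebra of simply-laced type, with Cartan subalgebra $\h$, highest root $\theta$, Weyl vector $\rho$ and Coxeter number $h$. Normalize the invariant form by $(\theta|\theta)=2$, and let $I^a$ be an orthonormal basis of $\g$. Repeated indices $a$ are summed over. Fix a Coxeter element $w$ of the Weyl group and set
\begin{equation*}
\zeta\coloneqq e^{2\pi i/h},\qquad m_s\coloneqq\dim\{y\in\h: wy=\zeta^sy\}.
\end{equation*}
Thus $m_s$ is the number of exponents of $\g$ congruent to $s$ modulo $h$. Fix also a non-zero $\chi\in\h$ with $w\chi=\zeta\chi$. It is regular: $\alpha(\chi)\neq0$ for every root $\alpha$ \cite{Kos}.

Every level in this paper is a positive integer or a positive irrational number, and in any tensor product at most one level is irrational. Let $\mathbb L_k(\lambda)$ be the irreducible $\widehat\g$-module of level $k$ whose top is the finite-dimensional $\g$-module of highest weight $\lambda$. Then $\mathbb L_k\coloneqq\mathbb L_k(0)$ is a vertex algebra, with conformal vector $\frac1{2(k+h)}I^a_{-1}I^a_{-1}\vac$. A superscript $(i)$ will refer to the $i^{\rm th}$ tensor factor.

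Under the diagonal action of $\widehat\g$ there is a decomposition (see \cite{Kac} for integer levels and \emph{e.g.} \cite{ACL} for irrational ones)
\begin{equation}\label{branch}
\mathbb L_{k_1}\ox\mathbb L_{k_2}=\bigoplus_\lambda M^\lambda\ox\mathbb L_{k_1+k_2}(\lambda),
\end{equation}
where $\lambda$ runs over dominant weights in the root lattice. The \emph{coset} is the vertex algebra $\W\coloneqq M^0$, and each $M^\lambda$ is a module over it. Its conformal vector is $\omega^{(12)}\coloneqq\omega^{(1)}+\omega^{(2)}-\omega^{\diag}$. As in \cite[\S6]{LVY2}, a multiple of this is a quadratic Gaudin state:
\begin{equation}\label{xi}
\xi_{12}\coloneqq\mu_{12}\,\omega^{(12)}=\frac1h\Big(k_2\omega^{(1)}+k_1\omega^{(2)}-I^{a(1)}_{-1}I^{a(2)}_{-1}\vac\Big),\qquad \mu_{12}\coloneqq\frac{k_1+k_2+h}{h}.
\end{equation}
The top of $\mathbb L_{k_1+k_2}(\lambda)$ has weight $\Delta_\lambda\coloneqq(\lambda|\lambda+2\rho)/(2h\mu_{12})$. If $\lambda\neq0$ is dominant and in the root lattice then $\lambda-\theta$ is a sum of positive roots, so
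\begin{equation}\label{gap}
\Delta_\lambda\geq\Delta_\theta=1/\mu_{12}.
\end{equation}

For $x\in\g$, the state
\begin{equation*}
\Sigma^x\coloneqq\big(k_2x^{(1)}_{-1}-k_1x^{(2)}_{-1}\big)\vac
\end{equation*}
is killed by the positive modes of the diagonal $\widehat\g$. Identifying the top of $\mathbb L_{k_1+k_2}(\theta)$ with $\g$, we therefore have $\Sigma^x=\sigma\ox x$ for a vector $\sigma\in M^\theta$. This is the \emph{adjoint field}. It spans the subspace of $M^\theta$ of lowest weight, and that weight is $1-1/\mu_{12}$.

\subsection{Main result}
For $s\geq1$, call $X\in\W_{s+1}$ a \emph{conserved density} of spin $s$ if $X_{(0)}\sigma\in L_{-1}M^\theta$. The space of \emph{local integrals of motion} of spin $s$ is
\begin{equation*}
\I_s(k_1,k_2)\coloneqq\{X\in\W_{s+1}: X_{(0)}\sigma\in L_{-1}M^\theta\}\big/\,T\W_s .
\end{equation*}

\begin{theorem}\label{thm: main}
Let $\g$ be simply-laced and $k\in\ZZ_{\geq1}$, with $(\g,k)\neq(\slt,1)$. The coset at levels $(k,1)$ has the following properties.
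\begin{itemize}
\item[$(i)$] For every $s\geq1$ we have $\dim\I_s(k,1)=m_s$.
\item[$(ii)$] For any two conserved densities $X$ and $\tilde X$ we have $X_{(0)}\tilde X\in T\W$. In particular $X_{(0)}$ and $\tilde X_{(0)}$ commute on every $\W$-module.
\end{itemize}
\end{theorem}

The proof is completed in \S\ref{sec: proof}.

\subsection{Generic level}
We quote two results. Let $\pi_0$ be the Heisenberg vertex algebra of $\h$, and $\pi_\lambda$ its Fock module with highest weight vector $e^\lambda$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\alpha_0\coloneqq-\theta$. Let $\W_\beta\subset\pi_0$ be the joint kernel of the screening operators $\oint e^{\beta\alpha_i}$, $i=1,\dots,r$. For generic $\beta$, meaning $\beta$ outside a countable set, this is the principal $W$-algebra of $\g$ at level $\beta^2-h$.

\begin{itemize}
\item[(FF)] \cite[\S\S4.6--4.7]{FF96} For generic $\beta$, the classes $X\in(\pi_0)_{s+1}/T(\pi_0)_s$ such that $X_{(0)}e^{\beta\alpha_i}\in L_{-1}\pi_{\beta\alpha_i}$ for $i=0,\dots,r$ form a space of dimension $m_s$. Each of them has a representative in $\W_\beta$.
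\item[(ACL)] \cite[Main Theorems 2 and 3]{ACL} Let $(k_1,k_2)=(\kappa,1)$ with $\kappa$ irrational and generic, and let $\beta^2=(\kappa+h)/(\kappa+h+1)$. Then $\W\cong\W_\beta$, and $M^\theta$ is the irreducible module with the same highest weight as $e^{\beta\alpha_0}$.
\end{itemize}
From now on, fix an irrational $\kappa>0$ for which both statements hold.

\begin{proposition}\label{prop: generic}
We have $\dim\I_s(\kappa,1)\geq m_s$ for all $s\geq1$.
\end{proposition}
\begin{proof}
Let $X\in\W_\beta$ represent a class in (FF), so that $X_{(0)}e^{\beta\alpha_0}=L_{-1}y$ with $y\in\pi_{\beta\alpha_0}$. Let $P$ be the $\W_\beta$-submodule generated by $e^{\beta\alpha_0}$. The image of $y$ in $\pi_{\beta\alpha_0}/P$ is killed by $L_{-1}$. All weights of this module lie in $-1/\mu_{12}+\ZZ$ and so are irrational. Hence $y\in P$ by Lemma \ref{lem: T}. Passing to the irreducible quotient $M^\theta$ of $P$, we see that $X$ is a conserved density. Finally, states independent modulo $T\pi_0$ are independent modulo $T\W_\beta$.
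\end{proof}

\section{Quadratic Hamiltonians and twisted derivatives}\label{sec: pencils}

\subsection{Two Gaudin models}\label{sec: models}
We consider two vertex algebras $V$ containing the coset $\W$ at levels $(k_1,k_2)$. In each we pick a state $b$, and a polynomial $f$ in a new variable $z$:
\begin{alignat*}{4}
&\text{(A)}\qquad & V&\coloneqq(\mathbb L_{k_1}\ox\mathbb L_{k_2}\ox\mathbb L_{k_3})^{\g[t]},\qquad & b&\coloneqq\xi_{13},\qquad & f&\coloneqq z(1-z),\\
&\text{(B)} & V&\coloneqq(\mathbb L_{k_1}\ox\mathbb L_{k_2})^{\h[t]}, & b&\coloneqq\Sigma^\chi, & f&\coloneqq z.
\end{alignat*}
Here invariants are taken for the diagonal action, and $\xi_{ij}$, $\mu_{ij}$ are defined as in \eqref{xi}. The conformal vector $\omega$ of $V$ is $\sum_i\omega^{(i)}$ minus that of the diagonal $\widehat\g$ or $\widehat\h$. Writing $\xi\coloneqq\xi_{12}$ and $\mu\coloneqq\mu_{12}$, we define
\begin{equation*}
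u(z)\coloneqq\xi+zb,\qquad H(z)\coloneqq u(z)_{(0)}.
\end{equation*}
In case (A), $u(z)$ is proportional to the density of the quadratic Gaudin Hamiltonian at $z_1$, with $z=(z_1-z_2)/(z_1-z_3)$. In case (B) it is the same density for two points and a constant term proportional to $\chi$, as in \cite{FFsol}.

The decomposition \eqref{branch} gives a splitting of $V$ with $\omega'=\omega^{(12)}$ and
\begin{equation*}
\text{(A)}\quad N^\lambda=\big(\mathbb L_{k_1+k_2}(\lambda)\ox\mathbb L_{k_3}\big)^{\g[t]},\qquad\qquad
\text{(B)}\quad N^\lambda=\mathbb L_{k_1+k_2}(\lambda)^{\h[t]}.
\end{equation*}
On vectors in $N^\lambda$ at depth $d\in\ZZ_{\geq0}$ below the top, $L''_0$ acts as $\Delta_\lambda+d$. Hence $V'=\ker L_0''=\W$. Note that $H(0)=\mu T'$.

\begin{lemma}\label{lem: first}
A state $X_0\in\W_{s+1}$ is a conserved density if and only if $b_{(0)}X_0\in T'V+T''V$.
\end{lemma}
\begin{proof}
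We claim that
\begin{equation}\label{bform}
b\in\CC\omega'+\vac\ox N^0+\sigma\ox\tau\qquad\text{for some }\tau\in N^\theta\setminus T''N^\theta.
\end{equation}
In case (B) we have $b=\sigma\ox\chi$, and $\chi$ has depth $0$. In case (A), put $K\coloneqq k_1+k_2$ and $J^a\coloneqq I^{a(1)}+I^{a(2)}$. Then $KI^{a(1)}_{-1}\vac=k_1J^a_{-1}\vac+\Sigma^{I^a}$. Moreover
\begin{equation*}
J^a_{-1}\Sigma^{I^a}=2k_2(k_1+h)\omega^{(1)}-2k_1(k_2+h)\omega^{(2)}+(k_2-k_1)I^{a(1)}_{-1}I^{a(2)}_{-1}\vac,
\end{equation*}
which by \eqref{xi} equals $K(K+2h)\omega^{(1)}$ modulo $\omega^{(12)}$ and $J^a_{-1}J^a_{-1}\vac$. Substituting into $\xi_{13}$ gives \eqref{bform} with
\begin{equation*}
\tau=\frac1{hK}\Big(\frac{k_3}{K+2h}\,J^a_{-1}I^a\ox\vac-I^a\ox I^a_{-1}\vac\Big).
\end{equation*}
This vector is non-zero and has depth $1$. It is not in $T''N^\theta$, because $N^\theta$ is zero at depth $0$.

By \eqref{skew}, $b_{(0)}X_0$ equals $-(X_0)_{(0)}b$ modulo $TV$. The operator $(X_0)_{(0)}$ kills $\vac\ox N^0$ and sends $\omega'$ into $T'\W$. So the image of $b_{(0)}X_0$ in
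\begin{equation*}
V/(T'V+T''V)=\bigoplus_\lambda (M^\lambda/T'M^\lambda)\ox(N^\lambda/T''N^\lambda)
\end{equation*}
is the class of $-\big((X_0)_{(0)}\sigma\big)\ox\tau$.
\end{proof}

\subsection{The twisted derivative}
On $V$-valued functions of $z$ we define the \emph{twisted derivative}
\begin{equation*}
\nabla\coloneqq f(z)\del_z+u(z)_{(1)}.
\end{equation*}
In case (A) put $\nu\coloneqq(k_1+k_2+k_3+h)/h$. It follows from \eqref{xi} that
\begin{equation}\label{sumxi}
\xi_{12}+\xi_{13}+\xi_{23}=\nu\omega,\qquad \mu_{12}+\mu_{13}+\mu_{23}=2\nu+1.
\end{equation}

\begin{lemma}\label{lem: nabla}
We have
\begin{equation*}
[\nabla,T]=H,\qquad [\nabla,H]=pH+qT,
\end{equation*}
where $p=\mu+(\mu_{13}-1)z$ and $q=-\nu(\nu-\mu_{23})z$ in case \textup{(A)}, and $p=\mu$ and $q=0$ in case \textup{(B)}.
\end{lemma}
\begin{proof}
The first identity is \eqref{com}.

In case (A) we have $V_1=0$. By \eqref{skew}, the product $A\cdot B\coloneqq A_{(1)}B$ on $V_2$ is then commutative, and $u_{(0)}u=\frac12T(u\cdot u)$. Hence $[u_{(1)},u_{(0)}]=\frac12(u\cdot u)_{(0)}$ by \eqref{boost}. We know that $\xi_{ij}\cdot\xi_{ij}=2\mu_{ij}\xi_{ij}$ and $\omega\cdot A=2A$. Squaring $\xi_{23}=\nu\omega-\xi_{12}-\xi_{13}$ and using \eqref{sumxi}, we get
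\begin{equation*}
\xi_{12}\cdot\xi_{13}=(\mu_{13}-1)\xi_{12}+(\mu_{12}-1)\xi_{13}-\nu(\nu-\mu_{23})\omega.
\end{equation*}
Therefore $[\nabla,H]$ is the zero mode of
\begin{equation*}
z(1-z)\xi_{13}+\mu_{12}\xi_{12}+z\,\xi_{12}\cdot\xi_{13}+z^2\mu_{13}\xi_{13}=pu+q\omega.
\end{equation*}

In case (B) we have $[b_{(1)},b_{(0)}]=0$ and $[\xi_{(1)},\xi_{(0)}]=\mu\xi_{(0)}$. Since $\sigma$ has weight $1-1/\mu$,
\begin{equation*}
[\xi_{(1)},b_{(0)}]-[\xi_{(0)},b_{(1)}]=(\xi_{(1)}b)_{(0)}=(\mu-1)b_{(0)}.
\end{equation*}
So $[\nabla,H]=zb_{(0)}+\mu\xi_{(0)}+(\mu-1)zb_{(0)}=\mu H$.
\end{proof}

A conservation law for $H$ is a pair $(X,Y)$ with $HX=TY$. Accordingly we set
\begin{equation*}
\delta(X,Y)\coloneqq HX-TY,\qquad \DD(X,Y)\coloneqq\big(\nabla X-Y,\ (\nabla-p)Y-qX\big).
\end{equation*}
Lemma \ref{lem: nabla} gives
\begin{equation}\label{intertwine}
\delta\circ\DD=(\nabla-p)\circ\delta,
\end{equation}
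so $\DD$ acts on conservation laws. By \eqref{boost} it acts on their charges as $\ad\nabla$:
\begin{equation}\label{adnabla}
HX=TY\quad\Longrightarrow\quad[\nabla,X_{(0)}]=(\nabla X-Y)_{(0)}.
\end{equation}

\subsection{Extension of integrals of motion}
Let $g$ be an element of the adjoint group of $\g$ which normalizes $\h$ and acts on it as $w$. In case (B), its diagonal action is an automorphism of $V$ of finite order. It fixes $\omega$, fixes $\W$ pointwise, and obeys $g\Sigma^y=\Sigma^{wy}$ for $y\in\h$. In particular $gb=\zeta b$.

Fix $s\geq1$. For $n\geq0$ define finite-dimensional spaces $E_n$ and $F_n$ by
\begin{alignat*}{3}
&\text{(A)}\qquad & E_n&\coloneqq V_{s+1}, & F_n&\coloneqq V_{s+2},\\
&\text{(B)} & E_n&\coloneqq\{v\in V_{s+1-n}:gv=\zeta^nv\},\qquad & F_n&\coloneqq\{v\in V_{s+2-n}:gv=\zeta^nv\}.
\end{alignat*}
Let $E\coloneqq\prod_nz^nE_n$ and $F\coloneqq\prod_nz^nF_n$. In both cases $\DD$ preserves $E\oplus E$, the operator $\nabla-p$ preserves $F$, and $\delta$ maps $E\oplus E$ to $F$. None of these maps lowers the order in $z$.

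\begin{theorem}\label{thm: extend}
In case \textup{(A)} suppose that $k_1+k_2$ is irrational. In case \textup{(B)} suppose that $k_1,k_2\in\ZZ_{\geq1}$ and $(h,k_1+k_2)\neq(2,2)$. Let $X_0\in\W_{s+1}$ be a conserved density. Then there exist $X,Y\in E$ such that
\begin{equation*}
X(0)=X_0,\qquad HX=TY,
\end{equation*}
and such that, modulo any power of $z$, the pair $(X,Y)$ is killed by a power of $\DD-\mu s$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem: first} there are $X_1,Y_1\in V$ with $\mu T'X_1+b_{(0)}X_0=TY_1$. Taking components for $L_0$, and for $g$ in case (B), we may assume they lie in $E_1$. The pair $v\coloneqq(X_0+zX_1,\ \mu X_0+zY_1)$ then obeys $\delta v=O(z^2)$.

Modulo $z^n$ the space $E\oplus E$ is finite-dimensional, so we can project $v$ to the generalized eigenspace of $\DD$ with eigenvalue $\mu s$. These projections are compatible as $n$ grows. Let $(X,Y)$ be their limit. Modulo $z$ we have $\DD v=\mu s\,v$, so $X(0)=X_0$.

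By \eqref{intertwine}, $\delta(X,Y)$ is the corresponding projection of $\delta v$ for the operator $\nabla-p$. Suppose it is not zero. Then its leading term is $z^nZ$ with $n\geq2$ and $0\neq Z\in F_n$. To leading order, $\nabla-p$ acts on $z^nF_n$ as the diagonalizable operator $n+\mu L'_0-\mu$. Therefore
\begin{equation}\label{resonance}
L'_0Z=\Big(s+1-\frac n\mu\Big)Z.
\end{equation}
It remains to show that there is no such $Z$.

In case (A), \eqref{resonance} says that $L''_0Z=(1+n/\mu)Z$. So some $N^\lambda$ has a non-zero vector at a depth $d$ with
\begin{equation*}
d+\frac{(\lambda|\lambda+2\rho)}{2h\mu}=1+\frac n\mu.
\end{equation*}
As $\mu$ is irrational, $d=1$ and $(\lambda|\lambda+2\rho)=2hn$. A $\g$-invariant at depth $1$ requires an invariant in the tensor product of $\g$ with the top of $\mathbb L_{k_1+k_2}(\lambda)$. Hence $\lambda=\theta$ and $n=1$, a contradiction.

In case (B), \eqref{resonance} says that $L''_0Z=(1-n+n/\mu)Z$. For $n\geq2$ this eigenvalue is less than $1/\mu$. By \eqref{gap}, $Z$ lies in $M^0\ox N^0$. There the eigenvalues of $L_0''$ are non-negative integers, so this one is zero. Thus $Z\in\W$ and $n=1+h/(k_1+k_2)$. Since $g$ fixes $\W$, we must have $\zeta^n=1$. If $h>2$ this fails because $0<n\leq1+h/2<h$. If $h=2$ then $k_1+k_2>2$ and $n$ is not an integer.
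\end{proof}

\section{Three-point case and the lower bound}\label{sec: three}

In this section we are in case (A), with
\begin{equation*}
(k_1,k_2,k_3)=(\kappa,1,k),\qquad k\in\ZZ_{\geq1}.
\end{equation*}
So $\mu_{12}$ and $\mu_{13}$ are irrational. Each pair $(ij)$ of sites defines a splitting of $V$ as in \S\ref{sec: models}, and we write $L_0^{(ij)}$ for the corresponding operator $L_0'$.

\subsection{A Fuchsian connection}
Fix $s\geq1$. Consider the holomorphic functions $Q(z)$, with values in the finite-dimensional space of local charges of spin $s$, such that
\begin{equation*}
[H(z),Q(z)]=0 .
\end{equation*}
Near $z=\infty$ we use $z^{-1}H(z)$ in place of $H(z)$. These functions form the kernel of a map of vector bundles on $\mathbb P^1$. They are therefore the sections of a subbundle $\K$ of the trivial bundle. Write $\K_z$ for its fibres. Since $\ad H(z)$ is generically injective on the quotient by $\K$, the constant term of any formal power series solution at $z=0$ lies in $\K_0$.

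Let $Q=X_{(0)}$ be a section of $\K$ near a finite point, with $X$ holomorphic. By Lemma \ref{lem: T}, $HX=TY$ with $Y$ holomorphic. So $[\nabla,Q]$ is a holomorphic family of local charges, by \eqref{adnabla}, and it commutes with $H$, by Lemma \ref{lem: nabla}. In the coordinate $\tilde z=1/z$ we have
\begin{equation}\label{infinity}
z^{-1}\nabla=\tilde z(1-\tilde z)\del_{\tilde z}+(\xi_{13}+\tilde z\xi_{12})_{(1)},
\end{equation}
which is $\nabla$ with the sites $2$ and $3$ exchanged, so the same argument applies at infinity. Hence the equation
\begin{equation}\label{fuchs}
z(1-z)\del_zQ+[u(z)_{(1)},Q]=0
\end{equation}
defines a connection on $\K$, regular except for simple poles at $0$, $1$ and $\infty$.

Let $S$ be the space of its flat sections over the interval $(0,1)$, so that $\dim S=\rank\K$. Define
\begin{align*}
S_0&\coloneqq\{Q\in S: z^{\mu_{12}s}Q\text{ is holomorphic at }z=0\},\\
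S_1&\coloneqq\{Q\in S: (1-z)^{-\nu s}Q\text{ is holomorphic at }z=1\}.
\end{align*}

\subsection{Local solutions}
Recall the method of Frobenius for a system $y\del_yQ=A(y)Q$ with $A$ holomorphic at $0$. If $A(0)v=\lambda v$, and $\lambda+n$ is not an eigenvalue of $A(0)$ for any integer $n\geq1$, then there is a solution $y^\lambda(v+O(y))$.

\begin{lemma}\label{lem: S0}
We have $\dim S_0\geq m_s$.
\end{lemma}
\begin{proof}
At $z=0$ the matrix $A(0)$ is $-\mu_{12}\ad L_0^{(12)}$ acting on $\K_0$. Elements of $\K_0$ commute with $H(0)=\mu_{12}T'$. By Lemma \ref{lem: split}, the only possible eigenvalues are $-\mu_{12}s$ and $0$, and their difference is irrational. If $X_0$ is a conserved density at levels $(\kappa,1)$, then $(X_0)_{(0)}$ lies in $\K_0$ by Theorem \ref{thm: extend}, and has eigenvalue $-\mu_{12}s$. By Lemma \ref{lem: T} and Proposition \ref{prop: generic}, these charges span a space of dimension at least $m_s$.
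\end{proof}

\begin{lemma}\label{lem: S1}
We have $\dim S-\dim S_1\leq\dim\I_s(k,1)$.
\end{lemma}
\begin{proof}
Put $y=1-z$ and use the splitting for the pair $(23)$, whose coset $\W$ has levels $(k,1)$. By \eqref{sumxi},
\begin{equation*}
u(z)=\nu\omega-(\xi_{23}+y\,\xi_{13}).
\end{equation*}
So elements of $\K_1$ commute with $T'$, and $A(0)=\nu s-\mu_{23}\ad L_0^{(23)}$. By Lemma \ref{lem: split}, $\K_1$ is the direct sum of eigenspaces $\K_1'$ and $\K_1''$ with eigenvalues $(\nu-\mu_{23})s$ and $\nu s$. The second eigenvalue is the larger, so $\dim S_1\geq\dim\K_1''$.

Again by Lemma \ref{lem: split}, an element of $\K_1'$ is $(X_0)_{(0)}$ for some $X_0\in\W_{s+1}$. It is the value of a section $(X_0+yX_1+\dots)_{(0)}$ of $\K$, which commutes with $(\xi_{23}+y\xi_{13})_{(0)}$. At order $y$, Lemma \ref{lem: T} gives
\begin{equation*}
\mu_{23}T'X_1+(\xi_{13})_{(0)}X_0\in TV.
\end{equation*}
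By Lemma \ref{lem: first}, with the sites $1$ and $3$ exchanged, $X_0$ is a conserved density. Hence $\dim\K_1'\leq\dim\I_s(k,1)$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm: lower}
For every simply-laced $\g$ and all integers $k,s\geq1$, we have $\dim\I_s(k,1)\geq m_s$.
\end{theorem}
\begin{proof}
By Lemmas \ref{lem: S0} and \ref{lem: S1}, it is enough to show that $S_0\cap S_1=0$. A non-zero element of the intersection has the form
\begin{equation*}
Q(z)=z^{-\mu_{12}s}(1-z)^{\nu s}P(z),
\end{equation*}
where $P$ is holomorphic near $[0,1]$. It has no monodromy about $0$ or $1$, so it is entire. The singularity at infinity is regular, so $P$ is a polynomial. Let $P_dz^d$ be its leading term. Then $P_d$ is a non-zero local charge commuting with $(\xi_{13})_{(0)}$, and \eqref{infinity} gives
\begin{equation*}
\mu_{13}\,[L_0^{(13)},P_d]=\big(d+(\nu-\mu_{12})s\big)P_d=\Big(d+\frac{ks}h\Big)P_d.
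\end{equation*}
The number $d+ks/h$ is positive and rational. But by Lemma \ref{lem: split} it must equal either $0$ or the irrational number $\mu_{13}s$.
\end{proof}

\begin{remark*}
For $s=1$ the charges $H(z)$ and $T$ span a subbundle of $\K$, on which \eqref{fuchs} is the hypergeometric equation of Gauss, by Lemma \ref{lem: nabla}. Hypergeometric equations in the couplings were also derived from several conserved currents of weight two in \cite{BBIST}, in the study of mass-coupling relations.
\end{remark*}

\section{Two-point case and the upper bound}\label{sec: two}

In this section we are in case (B), with $(k_1,k_2)=(k,1)$, $k\in\ZZ_{\geq1}$ and $(\g,k)\neq(\slt,1)$. Thus $\mu=1+(k+1)/h$.

\subsection{Homogeneous charges}
Call $Q(z)$ \emph{homogeneous of degree $s$} if
\begin{equation*}
Q(z)=\sum_{m=0}^sz^{s-m}Q_m,
\end{equation*}
where $Q_m$ is a local charge of spin $m$ and $gQ_mg^{-1}=\zeta^{s-m}Q_m$. For example, $X_{(0)}$ is homogeneous for every $X\in E$. Let $\Q_s$ be the space of those $Q(z)$, homogeneous of degree $s$, for which
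\begin{equation}\label{Qs}
[H,Q]=0,\qquad[\nabla,Q]=\mu s\,Q.
\end{equation}

\begin{lemma}\label{lem: lift}
For each conserved density $X_0\in\W_{s+1}$ there is a unique $Q\in\Q_s$ with $Q_s=(X_0)_{(0)}$.
\end{lemma}
\begin{proof}
Suppose $Q\neq0$ is homogeneous of degree $s$, commutes with $H$, and is killed by a power of $\ad\nabla-\mu s$. We claim that $Q_s\neq0$. Let $z^nQ_{s-n}$ be the term of lowest order in $z$. Then $Q_{s-n}$ commutes with $T'$ and is killed by a power of $n+\mu\ad L_0'-\mu s$. By Lemma \ref{lem: split}, $\mu s$ equals $n$ or $n+\mu(s-n)$. Since $\mu>1$ and $n\leq s$, this forces $n=0$.

The claim gives uniqueness. For existence take $Q=X_{(0)}$, with $X$ as in Theorem \ref{thm: extend}. The space $E$ is now finite-dimensional, so by \eqref{adnabla} a power of $\ad\nabla-\mu s$ kills $Q$. The claim applies also to $[\nabla,Q]-\mu sQ$, which has no constant term and must therefore vanish.
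\end{proof}

\subsection{Bosons and parafermions}
Let $y_i$ be an orthonormal basis of $\h$, and choose root vectors with $(e_\alpha|e_{-\alpha})=1$. The space $V_1$ consists of the states $\Sigma^y$, $y\in\h$. They generate a Heisenberg algebra of level $k(k+1)$. Set
\begin{equation*}
\omega^\bos\coloneqq\frac1{2k(k+1)}\sum_i\Sigma^{y_i}_{(-1)}\Sigma^{y_i},\qquad
\omega^\pf\coloneqq\omega^{(1)}-\frac1{2k}\sum_i\big(y^{(1)}_{i,-1}\big)^2\vac.
\end{equation*}
At level one the conformal vector is $\frac12\sum_i(y_{i,-1})^2\vac$ \cite{FK}. It follows that $\omega=\omega^\pf+\omega^\bos$. Decomposing $V$ into Fock modules makes this a second splitting of $V$. We denote its operators by $T^\pf$, $L_0^\pf$, $T^\bos$, $L_0^\bos$.

Both Virasoro actions are unitary \cite{GKO}. Hence $L_0^\pf$ and $L_0^\bos$ have non-negative eigenvalues, and
\begin{equation*}
V^\bos\coloneqq\ker T^\pf=\ker L_0^\pf,\qquad V^\pf\coloneqq\ker T^\bos=\ker L_0^\bos.
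\end{equation*}
(For $k=1$, which includes the Ising model, $\omega^\pf=0$ and $V^\bos=V$.)

In these terms \eqref{xi} reads
\begin{equation*}
\xi=\xi^0-\frac1h\sum_\alpha v_\alpha,\qquad \xi^0\coloneqq\frac1h\omega^\pf+\frac{k+1}h\omega^\bos,\qquad v_\alpha\coloneqq e^{(1)}_{\alpha,-1}e^{(2)}_{-\alpha,-1}\vac,
\end{equation*}
where $\alpha$ runs over all roots. For $k=1$ this is the lattice formula of \cite{DLMN}. We have
\begin{equation}\label{charge}
\Sigma^y_{(n)}v_\alpha=(k+1)\alpha(y)\,\delta_{n,0}\,v_\alpha,\qquad n\geq0.
\end{equation}

Write $B_n\coloneqq b_{(n)}$. The operators $B_0,B_1,B_2$ commute with one another and with $T^\pf$ and $L_0^\pf$. The derivation $B_0$ is diagonalizable, so states and their modes decompose into eigenvectors for it. We call the eigenvalue the \emph{momentum}. Since $\chi$ is regular, the component of $\xi$ of momentum zero is $\xi^0$, and
\begin{equation*}
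\xi=\xi^0+\sum_{\gamma\in\Gamma}\xi^\gamma,\qquad [B_n,\xi^\gamma_{(j)}]=\gamma\,\xi^\gamma_{(n+j)}\quad(\gamma\in\Gamma),
\end{equation*}
where $\Gamma=-\Gamma$ is the set of non-zero numbers $(k+1)\alpha(\chi)$. We introduce the usual effective Hamiltonian of second order perturbation theory about $z=\infty$,
\begin{equation*}
R\coloneqq\frac12\sum_{\gamma\in\Gamma}\frac1\gamma\,[\xi^\gamma_{(0)},\xi^{-\gamma}_{(0)}].
\end{equation*}
It is a local charge of spin $2$.

\begin{lemma}\label{lem: BR}
We have
\begin{equation*}
[B_2,R]=\frac{2(k+1)}hL_0^\bos+\frac{2(k+h)}{h^2}L_0^\pf.
\end{equation*}
\end{lemma}
\begin{proof}
By \eqref{com},
\begin{align*}
[B_2,R]&=\frac12\sum_{\gamma\in\Gamma}\Big([\xi^\gamma_{(2)},\xi^{-\gamma}_{(0)}]-[\xi^\gamma_{(0)},\xi^{-\gamma}_{(2)}]\Big)\\
&=\sum_{\gamma\in\Gamma}\Big(\big(\xi^\gamma_{(1)}\xi^{-\gamma}\big)_{(1)}+\frac12\big(\xi^\gamma_{(2)}\xi^{-\gamma}\big)_{(0)}\Big).
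\end{align*}
Take the components of momentum zero in the Virasoro relations $\xi_{(2)}\xi=0$ and $\xi_{(1)}\xi=2\mu\xi$. The first gives $\sum_\gamma\xi^\gamma_{(2)}\xi^{-\gamma}=0$. The second gives
\begin{equation*}
\sum_{\gamma\in\Gamma}\xi^\gamma_{(1)}\xi^{-\gamma}=2\mu\xi^0-\xi^0_{(1)}\xi^0=\frac{2(k+1)}h\omega^\bos+\frac{2(k+h)}{h^2}\omega^\pf.\qedhere
\end{equation*}
\end{proof}

If $X$ has momentum zero then, by \eqref{com},
\begin{equation}\label{B12}
[B_1,X_{(0)}]=(B_1X)_{(0)},\qquad[B_2,X_{(0)}]=2(B_1X)_{(1)}+(B_2X)_{(0)}.
\end{equation}

\begin{lemma}\label{lem: nil}
Let $P$ be a local charge of spin $m\geq1$ which commutes with $B_0$ and $B_1$. Then $(\ad B_2)^mP=0$.
\end{lemma}
\begin{proof}
Let $X_{(0)}$ be a local charge of any spin $j\geq0$ commuting with $B_0$ and $B_1$. We may take $X$ of momentum zero, so that $(B_1X)_{(0)}=0$ with $B_1X\in V_j$. If $j\geq2$ then $B_1X\in TV$ by Lemma \ref{lem: T}. If $j=1$ then $B_1X=0$ by \eqref{charge}. If $j=0$ then $B_1X\in\CC\vac$. In each case $(B_1X)_{(1)}$ is a local charge. So $[B_2,X_{(0)}]$ is a local charge of spin $j-2$, and it again commutes with $B_0$ and $B_1$. Iterating, $(\ad B_2)^mP$ is a local charge of spin $-m<0$.
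\end{proof}

\subsection{The component of spin zero}

\begin{proposition}\label{prop: inj}
If $Q\in\Q_s$ and $Q_0=0$, then $Q=0$.
\end{proposition}
\begin{proof}
Suppose not, and let $m\geq1$ be least with $Q_m\neq0$. Put $Q_j\coloneqq0$ for $j>s$. The highest powers of $z$ in \eqref{Qs} give
\begin{gather}
[B_0,Q_m]=0,\qquad [B_1,Q_m]=0,\label{e0}\\
[B_0,Q_{m+1}]+[\xi_{(0)},Q_m]=0,\label{e1}\\
[B_0,Q_{m+2}]+[\xi_{(0)},Q_{m+1}]=0,\label{e2}\\
[B_1,Q_{m+1}]+[\xi_{(1)},Q_m]=(\mu s-s+m)Q_m.\label{e3}
\end{gather}
Let $Q_{m+1}^\gamma$ be the component of $Q_{m+1}$ of momentum $\gamma$, and note that $\xi^0_{(0)}=\frac{k+1}hT-\frac khT^\pf$. Equation \eqref{e1} yields
\begin{equation*}
[T^\pf,Q_m]=0,\qquad Q^\gamma_{m+1}=-\frac1\gamma[\xi^\gamma_{(0)},Q_m]\quad(\gamma\in\Gamma).
\end{equation*}
By the Jacobi identity, $[R,Q_m]=-\sum_{\gamma\in\Gamma}\gamma^{-1}[\xi^{-\gamma}_{(0)},[\xi^\gamma_{(0)},Q_m]]$. So the component of momentum zero in \eqref{e2} is
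\begin{equation}\label{eff}
[R,Q_m]=\frac kh\,[T^\pf,Q^0_{m+1}].
\end{equation}
By Lemma \ref{lem: split}, $Q_m=Q^\bos+Q^\pf$, where the summands are zero modes of states of weight $m+1$ in $V^\bos$ and $V^\pf$. Since $b\in V^\bos$, the charge $Q^\pf$ commutes with every $B_n$. Hence $Q^\bos$ commutes with $B_0$ and $B_1$, by \eqref{e0}.

We first show that $Q^\bos=0$. Let $\Pi$ be the projection onto $V^\bos$ along the other eigenspaces of $L_0^\pf$, and let $\bar R\coloneqq\Pi R|_{V^\bos}$. The operators $Q^\pf$ and $T^\pf$ vanish on $V^\bos$. They also strictly raise $L_0^\pf$, so $\Pi$ kills their images. The operators $Q^\bos$, $B_2$ and $L_0$ commute with $\Pi$. So on $V^\bos$, equation \eqref{eff} and Lemma \ref{lem: BR} become
\begin{equation*}
[\bar R,Q^\bos]=0,\qquad[B_2,\bar R]=\frac{2(k+1)}hL_0.
\end{equation*}
Also $[L_0,\bar R]=2\bar R$ and $[L_0,B_2]=-2B_2$. Thus $\bar R$, $L_0$ and $-\frac h{2(k+1)}B_2$ form an $\slt$-triple in $\End V^\bos$. For its adjoint action, the restriction of $Q^\bos$ is killed by the raising operator and has weight $m$. If it were non-zero, its image under $(\ad B_2)^m$ would be non-zero, contrary to Lemma \ref{lem: nil}. So $Q^\bos$ vanishes on $V^\bos$. By Lemma \ref{lem: T}, applied to the vertex algebra $V^\bos$, its density is a translate, and $Q^\bos=0$.

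Now $Q_m=X_{(0)}$ with $X\in V^\pf$, so $[\xi^0_{(1)},Q_m]=\frac mhQ_m$. Write $Q^0_{m+1}=\tilde X_{(0)}$ with $\tilde X$ of momentum zero. The component of momentum zero in \eqref{e3} is
\begin{equation*}
[B_1,Q^0_{m+1}]=\eta\,Q_m,\qquad\eta\coloneqq(\mu-1)s+m-\frac mh>0.
\end{equation*}
By \eqref{B12} and Lemma \ref{lem: T} we get $B_1\tilde X\in\eta X+TV$, and then
\begin{equation*}
[B_2,Q^0_{m+1}]=2\eta X_{(1)}+Z_{(0)}
\end{equation*}
for some $Z\in V_m$. Apply $\ad B_2$ to \eqref{eff}. Using Lemma \ref{lem: BR} and $[T^\pf,X_{(1)}]=(TX)_{(1)}=-X_{(0)}$, we find
\begin{equation*}
\Big(\frac{2(k+h)m}{h^2}+\frac{2k\eta}h\Big)X_{(0)}=\frac kh\,(T^\pf Z)_{(0)}.
\end{equation*}
The coefficient on the left is positive, so $X\in T^\pf V+T^\bos V$ by Lemma \ref{lem: T}. Project onto $V^\pf$ along the other eigenspaces of $L_0^\bos$. This fixes $X$, kills $T^\bos V$ and commutes with $T^\pf$. Hence $X\in T^\pf V^\pf=TV^\pf$, and $Q_m=0$, a contradiction.
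\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}\label{sec: proof}
Given a conserved density $X$ of spin $s$, let $Q\in\Q_s$ be its lift from Lemma \ref{lem: lift}. By \eqref{charge}, $Q_0=\Sigma^y_{(0)}$ for a unique $y\in\h$. The condition $gQ_0g^{-1}=\zeta^sQ_0$ says that $wy=\zeta^sy$. We obtain a linear map
\begin{equation}\label{iso}
\I_s(k,1)\longrightarrow\{y\in\h:wy=\zeta^sy\}.
\end{equation}
If $y=0$ then $Q=0$ by Proposition \ref{prop: inj}, so $X_{(0)}=0$ and $X\in T\W$. Thus \eqref{iso} is injective. By Theorem \ref{thm: lower} it is an isomorphism, which proves $(i)$.

Let $\tilde X$ be a second conserved density, of spin $\tilde s$, with lift $\tilde Q$. The commutator $[Q,\tilde Q]$ belongs to $\Q_{s+\tilde s}$. Its component of spin zero is $[\Sigma^y_{(0)},\Sigma^{\tilde y}_{(0)}]=0$, so it vanishes by Proposition \ref{prop: inj}. Setting $z=0$ gives $(X_{(0)}\tilde X)_{(0)}=0$, and $(ii)$ follows from Lemma \ref{lem: T}.\qed

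\begin{remark*}
In the scattering theory, the values of the charge of spin $s$ on the particles are described by a Coxeter eigenvector with eigenvalue $\zeta^s$ \cite{Dor}. The isomorphism \eqref{iso} attaches such an eigenvector to the conserved density itself.
\end{remark*}

\section{Type $\mathsf E_8$ and the Ising model}\label{sec: ising}

We return to the problem of the introduction.

\begin{corollary}
Let $s\geq1$. The states $X\in L(\frac12,0)$ of weight $s+1$ which obey \eqref{ising}, taken modulo the image of $L_{-1}$, form a space of dimension one if $\gcd(s,30)=1$, and of dimension zero otherwise. Their zero modes all commute.
\end{corollary}
\begin{proof}
Take $\g=\mathsf E_8$ and $k=1$, so that $h=30$ and $\mu=16/15$. The coset has central charge $8+8-\frac{31}2=\frac12$, and $\sigma$ has weight $1-1/\mu=\frac1{16}$. The modules $M^\lambda$ are unitary, so they are direct sums of copies of $L(\frac12,\Delta)$ with $\Delta\in\{0,\frac1{16},\frac12\}$ \cite{FQS}. The weights of $M^0$ are integers, and its subspace of weight $0$ is spanned by the vacuum. The weights of $M^\theta$ lie in $\frac1{16}+\ZZ$, and its subspace of weight $\frac1{16}$ is spanned by $\sigma$. Hence $\W=L(\frac12,0)$ and $M^\theta=L(\frac12,\frac1{16})$. The exponents of $\mathsf E_8$ are $1,7,11,13,17,19,23,29$, and Theorem \ref{thm: main} applies.
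\end{proof}

Other choices of $\g$ and $k$ give other familiar models, for which the spins below were proposed in \cite{Z1,EY,CM,FZ}. In each case Theorem \ref{thm: main} says that the listed spins occur exactly once, and that no others occur.

\begin{center}
\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lllll}
$\g$ & $k$ & model & weight of $\sigma$ & spins\\ \hline
$\mathsf E_7$ & $1$ & tricritical Ising & $\frac1{10}$ & $1,5,7,9,11,13,17 \bmod 18$\\
$\mathsf E_6$ & $1$ & tricritical three-state Potts & $\frac17$ & $1,4,5,7,8,11\bmod 12$\\
$\mathsf A_{n-1}$, $n\geq3$ & $1$ & $\ZZ_n$ parafermions & $\frac2{n+2}$ & not divisible by $n$\\
$\mathsf A_1$ & $\geq2$ & minimal model $(k+2,k+3)$ & $\frac{k+1}{k+3}$ & odd
\end{tabular}
\end{center}

\begin{remark*}
The exception in Theorem \ref{thm: main} is a real one. For $(\g,k)=(\slt,1)$ the coset is the even part of the algebra of a free fermion $\psi$, and $\sigma=\psi$. Every even polynomial in $\del\psi,\del^2\psi,\dots$ is then a conserved density. For instance $\del\psi\,\del^2\psi\,\del^3\psi\,\del^4\psi$ gives a second integral of motion of spin $11$, besides the bilinear one. This is also the one case in which the Coxeter symmetry fails to exclude a solution of \eqref{resonance}.
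\end{remark*}

\end{document}
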